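# Lanford's conjecture and the random mapping law for discretized expanding maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Round a smooth expanding circle map to a grid of $N$ points. We prove that for almost every map, in every smoothness class up to $C^\infty$, the rounded iterates have the correct statistics up to time $N^{1/2-\delta}$. The best previous range was $c\log N$. We also prove that the orbits have the scaling limit of a uniform random mapping, with an explicit constant. For Baire generic maps we prove the opposite: Lanford's conjecture fails, and the limit measures of the discretizations accumulate on every invariant measure.

## 1. Introduction

Let $f$ be a $C^{1+\theta}$ circle map with $f'>1$, and let $\mu_f=\rho_f\,dx$ be its SRB measure. Let $f_N$ be $f$ followed by rounding to the nearest multiple of $1/N$. Let $\lambda$ be the uniform measure on this grid, and $\mu_N$ the Cesàro limit in $k$ of $(f_N^k)_*\lambda$. We address three questions.

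1. Lanford [L] asked whether computed orbits have the right statistics for $\log N\ll k\ll\sqrt N$. Guihéneuf [G1] states the conjecture as follows: for a generic $C^2$ expanding map, $(f_N^k)_*\lambda\to\mu_f$ in this range.
2. Does $f_N$ behave like a random mapping, with orbits of length about $\sqrt N$? This is an old heuristic [GOY, L], which [G1] describes as out of reach.
3. Does $\mu_N\to\mu_f$ for a generic $C^r$ map, $r>1$? This was asked by Guihéneuf and Monge [GM], whose simulations suggested a positive answer.

**Previous results.** Convergence to $\mu_f$ was known for $1\ll k\le c\log N$ [G1]. For fixed $k$, the roundoff errors and the image of $f_N^k$ were described by Vladimirov, Flockermann and Guihéneuf; see [G1, GM]. It follows that generically $f_N$ has $o(N)$ periodic points. The exact asymptotics of the Cramér distance for fixed $k$ is in [GM]. For generic $C^1$ maps, the limit measures of a single generic starting point accumulate on all invariant measures [G2], but this gives no information on $\mu_N$. For smooth maps beyond logarithmic times, the evidence known to me is numerical [L, GM, AC].

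**The random map.** Fix a $C^\infty$ function $\psi\ge0$, supported in $[-1,1]$, with $\sum_{b\in\mathbb Z}\psi(x-b)=1$. Let $f_0$ be any $C^{1+\theta}$ expanding map, and put
$$f(x)=f_0(x)+\sum_{i\ge1}a_i\sum_{b\in\mathbb Z}U_{i,\,b\bmod 2^i}\,\psi(2^ix-b).$$
The $U_{i,b}$ are independent and uniform on $[-1,1]$. We assume that $a_i/a_{i+1}\ge8$, and that $a_1>0$ is small enough for these maps to be uniformly expanding. We also assume $a_i/a_{i+1}\le R_i$ for large $i$, where $R_i\to\infty$ is a sequence, independent of $f_0$, chosen in §7.3.

Geometric sequences $(a_i)$ give perturbations of any finite smoothness. The choice $a_i/a_{i+1}=R_i$ gives $C^\infty$ perturbations. The map $f$ is sampled once and does not depend on $N$.

**Theorem A.** *Almost surely, for every $\delta>0$ and every continuous $\phi$,*
$$\max_{0\le k\le N^{1/2-\delta}}\Big|\int\phi\circ f_N^k\,d\lambda-\int\phi\circ f^k\,dx\Big|\longrightarrow0.$$
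*In particular $(f_N^k)_*\lambda\to\mu_f$ whenever $1\ll k\le N^{1/2-\delta}$. This property is prevalent, in the sense of [HSY], among $C^r$ expanding maps for every $1<r\le\infty$.*

Choose independent uniform grid points $x_1,x_2,\dots$ and follow their orbits in turn, listing each point when it is first visited. Stop the $l$-th orbit when it reaches a listed point. Let $t_l$ be the length of the list at that moment, and $s_l$ the position in the list of the point reached. Put
$$\sigma(f)^2=\int\rho_f^2\,\Big(1-\frac1{f'}\Big)\,dx .$$

**Theorem B.** *In the sense of finite-dimensional distributions,*
$$\frac{\sigma(f)}{\sqrt N}\,(t_l,s_l)_{l\ge1}\ \Longrightarrow\ (\Gamma_l,\,u_l\Gamma_l)_{l\ge1},$$
*where $\Gamma_1<\Gamma_2<\cdots$ is a Poisson process of intensity $t\,dt$ and the $u_l$ are independent and uniform on $[0,1]$. Moreover, in probability, $\mu_N\to\mu_f$, and $(f_N^{k_N})_*\lambda\to\mu_f$ whenever $1\ll k_N\ll\sqrt N$.*

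This is the limit law for a uniform random mapping of $N/\sigma(f)^2$ points (compare [AP]). It determines the tail lengths, the cycle lengths, and the partition of the $x_l$ into basins. For example, the orbit of $x_1$ has more than $t\sqrt N/\sigma(f)$ points with probability tending to $e^{-t^2/2}$.

**Theorem C.** *Let $1\le r\le\infty$. For a Baire generic $C^r$ expanding map $f$, the sequence $(\mu_N)$ accumulates on every $f$-invariant probability measure. For each fixed point $z$ of $f$, there are $N_i\to\infty$ and $\log N_i\ll k_i\ll\sqrt{N_i}$ with $(f_{N_i}^{k_i})_*\lambda\to\delta_z$.*

So the conjecture as stated in [G1] is false, and question 3 has a negative answer in every regularity. Both statements are true in probability. We do not obtain almost sure convergence in the full range $k=o(\sqrt N)$, and we do not treat the analytic category.

**Method.** At precision $1/N$, a very smooth random map has only $N^c$ independent parameters, far fewer than the $\sqrt N$ steps of an orbit. We reveal these parameters in stages. At each stage the rounding remains undecided only at a sparse set of sites. For a long time the orbit meets these sites in independent places, so it is a Markov chain. An entropy argument shows that if the chain of one stage mixes, then so does the chain of the next. Boundedly many stages reach time $\sqrt N$.

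## 2. Set-up

Write $L=\log N$. A quantity is *negligible* if it is $O(N^{-A})$ for all $A$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. The letter $K$ denotes deterministic quantities $N^{o(1)}$, and $Y\prec Z$ means $Y\le KZ$, w.o.p. if these are random.

We use two consequences of Markov's inequality. If $\mathbb EY^k\le KZ^k$ for each fixed $k$, then $Y\prec Z$. A negligible event has negligible conditional probability w.o.p.

The symbol $\|\cdot\|$ denotes total variation for measures, and distance to $\mathbb Z$ for reals. We freely use bounded distortion for expanding maps, and the uniform exponential convergence of $\mathcal L^t1$ to the invariant density, where $\mathcal L$ is the transfer operator.

### 2.1 Levels

Until §7.3, fix $R$ and assume $8\le a_i/a_{i+1}\le R$ and $1/R\le a_1\le1$. Identify the grid with $V=\mathbb Z/N$, call its elements *sites*, and write $F=f_N$. Distances between sites are measured on the circle unless stated otherwise.

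Let $\beta$ be the reciprocal of a large integer. The exponents $c$ in §§2 and 6 depend only on $R$, and we take $3\beta$ smaller than all of them. Put
$$\Lambda=N^{\beta/100},\qquad J=1+50(1-\beta)/\beta,\qquad T_0=\lceil e^{L^{0.6}}\rceil .$$
Choose indices $i_0<\dots<i_J\le L$ such that $\eta_j=Na_{i_j}$ satisfies
$$\eta_0\asymp e^{L^{0.7}},\qquad \eta_j\asymp e^{-\sqrt L}\,\Lambda^{1-j}\quad(1\le j\le J).$$
Thus $N\eta_J^2=N^{\beta-o(1)}$. Put $\varepsilon=2^{-i_0}$, so that $N^{-0.34}\le\varepsilon\le N^{-c}$. Dyadic intervals of length $\varepsilon$ are called *cells*.

The *active* variables are the *base variables* $U_{i_0,b}$, and the $U_{i_j,b}$ with $1\le j\le J$ and $b$ odd. Fix all other variables, and let $g$ be the map obtained by setting the active ones to $0$. We assume only that $1+1/R\le g'\le R$ and that $g'$ is $(1/R)$-Hölder with constant $R$. All estimates are uniform in these data. Write $d=\deg g$ and $\sigma=\sigma(g)$. Note that $f-g\to0$ in $C^2$.

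For $j\ge1$, the supports of the active bumps of index $i_j$ partition the circle into dyadic intervals, the *$j$-blocks*. These partitions are nested and refine the cells. Let $U_j(x)$ and $\psi_j(x)$ be the variable and the bump of the $j$-block of $x$. Then
$$F(x)=\Big\lfloor h_j(x)+\sum_{l=j}^J\eta_lU_l(x)\psi_l(x)\Big\rfloor,$$
where $h_j(x)$ is the sum of $Ng(x/N)+\frac12$, the base term, and the terms with $1\le l<j$.

Generate each variable $U_j$, $j\ge1$, as follows. Choose $v$ uniformly in $[\frac12,1]$. Let the variable equal $v$ or $-v$ with probability $\frac14$ each. Otherwise call it *diffuse* and choose it uniformly in $[-\frac12,\frac12]$. The result is uniform on $[-1,1]$. From now on we condition on all the $v$'s.

For a $j$-block $B$, let $A_B=\{x\in B:\|h_j(x)\|\le2\eta_j\}$. Call $B$ *open* if $|A_B|\le\eta_jN^{1-2\beta}$ and:

- for $j=1$, the block $B$ misses the set $Z$ defined in §2.2;
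- for $j>1$, the parent of $B$ is open, its variable is diffuse, and $\psi_{j-1}\ge\frac12$ on $B$.

Let $\mathcal F_0$ be trivial. Let $\mathcal F_j$ reveal the base variables, the variables $U_l$ with $l<j$, and all active variables inside $j$-blocks that are not open. This is a filtration. Given $\mathcal F_j$, the unrevealed variables keep their original product law. Define the Markov kernels
$$P_j(x,y)=\mathbb P(F(x)=y\mid\mathcal F_j).$$
A site $x$ is a *$j$-flip* if $P_j(x,\cdot)$ is not a point mass. Let $S_j$ be the set of $j$-flips.

**Lemma 1.**

1. For $j\ge1$, a $j$-flip has two successors, each of probability at least $4^{-J}$.
2. We have $\mathbb P(x\in S_1)\le C\eta_1$. For $j\ge1$, $S_{j+1}\subset S_j$ and $\mathbb P(x\in S_{j+1}\mid\mathcal F_j)\le C/\Lambda$.
3. Each $j$-flip lies in $A_B$ for an open $j$-block $B$. There is an $\mathcal F_1$-measurable family $\mathcal A$ of at most $N^C$ sets containing all singletons and all possible sets $A_B$.
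4. At least $cN$ sites satisfy $\mathbb P(x\in S_J)\ge c\eta_J$.

*Proof.* The unrevealed sum has modulus at most $2\eta_j$. It takes each of its extreme values with probability at least $4^{-J}$. This gives (1) and the first part of (3).

A $(j+1)$-flip requires $U_j(x)$ to be diffuse, $\psi_j(x)\ge\frac12$, and $\|h_{j+1}(x)\|\le2\eta_{j+1}$. A $1$-flip requires $\|h_1(x)\|\le2\eta_1$. This gives (2). Given $\mathcal F_1$, the set $A_B$ is determined by the position of $(U_l)_{l<j}$ relative to $O(N)$ hyperplanes. This completes (3).

For (4), take $x$ such that its $1$-block misses $Z$, $\psi_j(x)\ge\frac34$ for all $j$, and $|\psi'|\ge c$ near the relative position of $x$ in its cell. The ratios of successive scales tend to infinity, so a positive proportion of sites qualify.

Condition on diffuse values of $U_1(x),\dots,U_{J-1}(x)$. The base term at $x$ is $\eta_0W$, where $W=\theta_xU+(1-\theta_x)U'$ and $U,U'$ are the base variables of the cell. The event $E=\{\|h_J(x)\|<\eta_J/4\}$ depends only on $W$, and $\mathbb P(E)\asymp\eta_J$.

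At a site $x'$ of the same $j$-block, $k\ge1$ sites away, the base term is $\eta_0W+\eta_0(\theta_{x'}-\theta_x)(U-U')$. Here $|\theta_{x'}-\theta_x|\ge ck/(N\varepsilon)$. The pair $(W,U-U')$ has bounded density, so
$$\mathbb P(x'\in A_B\mid E)\le C\eta_j(1+N\varepsilon/k).$$
Hence $\mathbb E[\,|A_B|\mid E]\le1+C\eta_jN\varepsilon L=o(\eta_jN^{1-2\beta})$. So, given $E$, all blocks containing $x$ are open with probability $1-o(1)$, and then $x\in S_J$. ∎

### 2.2 Paths

Given $\mathcal F_j$, we group the remaining randomness into independent *coordinates*.

- For $j\ge1$ there is one coordinate for each open $j$-block. A $j$-flip *touches* the coordinate of its block. Other sites touch nothing.
- For $j=0$ a coordinate consists of a base variable and all finer variables in the cell to its right. Each site touches the coordinates of the two endpoints of its cell.

All later data at a site depend only on the coordinates it touches.

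The *sources* of a path $x_0,\dots,x_t$ are $x_0,\dots,x_{t-1}$. A path touches what its sources touch. In a list of paths, a source is *crowded* if it touches a coordinate also touched by another source in the list. For a kernel $P$ and a list $\Gamma$, let $P(\Gamma)$ be the product of the transition probabilities.

Let $\kappa$ be the bi-Hölder conjugacy from $g$ to $z\mapsto dz$, and put $D(x,x')=\|\kappa(x/N)-\kappa(x'/N)\|$. Fix a multiple $n_0\asymp L$ of $40$, small enough that $R^{8n_0}\le1/\varepsilon$ and that points at distance at most $\varepsilon^{1/4}$ have $D\le d^{-n_0}/100$. Let
$$Z=\{z:\|g^pz-z\|\le\varepsilon^{1/2}\text{ for some }1\le p\le n_0\}.$$
The cells meeting $Z$ have total length $O(d^{n_0}\varepsilon^{1/2})=o(1)$.

Given $\Sigma\subset V$, empty by default, a time $s$ is *$k$-old* if $D(x_s,x)\le d^{-k}$ for some $x\in\Sigma\cup\{x_0,\dots,x_{s-1}\}$. Let $\chi_k$ be the least number of intervals of $k/4$ consecutive times that cover the $k$-old times.

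A path is *admissible* if its sources are distinct and any $T_0$ or fewer consecutive sources have $\chi_{n_0/10}\le r_*$. The constant $r_*$ is fixed in Lemma 9. Subpaths of admissible paths are admissible. A path is *clean* at level $j$ if it is admissible and has no crowded source.

### 2.3 Two tools

Let $P'$ be $P_{j+1}$ or the deterministic kernel $F$. Chains run independently with the same kernel $P'$ are called *replicas*. Their *annealed* law is the average over the coordinates, given $\mathcal F_j$. An annealed chain moves according to $P_j$ as long as it touches only new coordinates. In particular,
$$\mathbb E[P'(\Gamma)\mid\mathcal F_j]=P_j(\Gamma)\quad\text{if }\Gamma\text{ has no crowded source.}\tag{2.1}$$

If $j\ge1$, the list $\Gamma$ has $m$ crowded sources, and $\Phi\ge0$ depends on $e$ coordinates, then
$$\mathbb E[\Phi P'(\Gamma)\mid\mathcal F_j]\le4^{J(m+e)}\,\mathbb E[\Phi\mid\mathcal F_j]\,P_j(\Gamma).\tag{2.2}$$
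To see this, drop the at most $m+e$ dependent factors, use independence, and restore them by Lemma 1(1).

We also use Talagrand's inequality [T]. In a product probability space, $\mathbb P(A)\,\mathbb P(d_T(\omega,A)\ge t)\le e^{-t^2/4}$, where
$$d_T(\omega,A)=\sup_{\|w\|_2\le1}\ \inf_{\omega'\in A}\sum_{b:\,\omega_b\ne\omega'_b}w_b .$$

**Lemma 2.** Let $Y=\sum_\Gamma Y_\Gamma\le N^C$, where each $Y_\Gamma\ge0$ depends on a fixed set of at most $n$ coordinates. Let $I_b$ be the sum of the terms whose set contains $b$. If $\max_bI_b\le u$ w.o.p., then $|\sqrt Y-\sqrt{\mathbb EY}|\prec\sqrt{nu}+N^{-10}$.

*Proof.* We have
$$\sqrt{Y(\omega)}-\sqrt{Y(\omega')}\le\sum_{b:\,\omega_b\ne\omega'_b}I_b(\omega)/\sqrt{Y(\omega)},$$
and $\sum_bI_b^2/Y\le nu$ w.o.p. Talagrand's inequality with $t=L$ shows that w.o.p. $\sqrt Y$ is within $L\sqrt{nu}$ of its median. The claim follows. ∎

## 3. The inductive statement

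Fix $j\ge1$ and an integer $\tau$. Write $P=P_j$, $\pi=\lambda P^\tau$ and $q=\tau^2/N$. Let $\mathbf P_\nu$ be the law of the $P$-chain started from $\nu$. Paths are cut into consecutive *windows* of $\tau$ steps. Two paths *interact* if they share a site or touch a common coordinate.

A *fork* is a path leading to a flip $x$, together with two branches leaving $x$ through its two successors. Its weight is the product of the initial probability, the transition probabilities at sources other than $x$, and
$$w_j(x)=(\eta_j/\eta_J)\,\mathbb P(x\in S_J\mid\mathcal F_j)\le C.$$
It is *clean* if both root-to-tip paths are admissible and its sources are distinct and uncrowded. Here the common part is listed once.

Let $X,X'$ be two paths, and let $s'$ be the first time at which $X'$ is at a source of $X$. They *collide at $(i,i')$* if this source lies in window $i$, the time $s'$ lies in window $i'$, and $X$ and $X'[0,s']$ are admissible. The collision is *clean* if these two paths have no crowded source and the path which follows $X'$ until $s'$, and then $X$, is admissible. Otherwise it is *dirty*.

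Finally, let $\Psi_j(x,x')$ be the probability, given $\mathcal F_j$, that $x$ and $x'$ are $J$-flips in the same $J$-block. Put $\mathrm{Adj}_{i,i'}=\sum\Psi_j(X_s,X'_{s'})$. The sum is over $s$ in window $i$ and $s'$ in window $i'$ such that $X[0,s+1]$ and $X'[0,s'+1]$ are admissible and have no common source.

**Proposition 3.** There are integers $T_0=\tau_1\mid\tau_2\mid\dots\mid\tau_J$ with $1\le\eta_j\tau_j\prec1$ such that the following hold w.o.p. for each $j$, with $\tau=\tau_j$.

- **(H1)** There are $\ell\prec1$ and $m=o(L)$ with the following property. For two independent chains from arbitrary sites, it is negligibly likely that they have admissible initial segments of length at most $\tau$, with no common source, containing more than $\ell$ flips or more than $m$ crowded sources.
- **(H2)** A chain of length $10\tau$ from $\lambda$ is inadmissible with probability $\prec q$, and not clean with probability $\prec N^{-3\beta/4}$. It visits any given $A\in\mathcal A$ with probability $\prec q+\tau|A|/N$.
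- **(H3)** For every $x$, $\ \sum_y\big(\mathbf P_x(X[0,\tau]\text{ admissible},X_\tau=y)-\pi(y)\big)_+\prec q$.
- **(H4)** The clean forks of length $3\tau$ from $\pi$ that branch in the first window have total weight $\succ1$.
- **(H5)** Two independent chains of length $3\tau$ from $\pi$ collide cleanly at $(2,2)$ with probability $(\sigma^2+o(1))q$. The probability of a dirty collision at $(2,2)$, and $\mathbf E\,\mathrm{Adj}_{2,2}$, are both $\prec N^{-\beta/2}q$.
- **(H6)** For a fixed continuous $\phi$, $\pi(\phi)=\mu_g(\phi)+o(1)$.

Note that $q\prec N^{-\beta}$ at every level. The proposition is proved in §§4–6. First we draw consequences of (H1)–(H3) at a single level. By (H1), we may always discard admissible windows with more than $\ell$ flips.

By (H3), any functional $0\le\Phi\le1$ of the path after time $\tau$ satisfies
$$\mathbf E_x[\Phi;\ X[0,\tau]\text{ admissible}]\le\mathbf E_\pi\Phi+Kq.\tag{3.1}$$
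Combine this with (H2). Given any past, the probability that the next window is admissible and the one after it
$$\begin{array}{ll}\text{visits }A\in\mathcal A&\text{is }\prec q+\tau|A|/N,\\ \text{touches a given coordinate}&\text{is }\prec N^{-\beta},\\ \text{meets a given window with at most }\ell\text{ flips}&\text{is }\prec q.\end{array}\tag{3.2}$$
The second line uses $|A_B|\le\eta_jN^{1-2\beta}$. For the third, a chain that meets a window must follow it to one of its flips or to its last site.

**Lemma 4.** Consider a chain with $n$ windows, started from $\lambda$ or $\pi$.

1. Some two consecutive windows form an inadmissible path with probability $\prec nq$. Also $\mathbf E\|\delta_{X_t}P^\tau-\pi\|\prec nq$ for $t\le n\tau$.
2. The chain visits $A\in\mathcal A$ with probability $\prec n(q+\tau|A|/N)$.
3. It is inadmissible with probability $\prec n^2q$, and not clean with probability $\prec nN^{-3\beta/4}+n^2N^{-\beta}$.

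*Proof.* Sum over the first window in which the event, or a failure of admissibility, occurs. Use (3.1) and (H2) for events within consecutive windows, and (3.2) for the others. Finally, (H3) gives $\|\delta_zP^\tau-\pi\|\le Kq+\mathbf P_z(X[0,\tau]\text{ inadmissible})$. ∎

Let $\Phi$ be $\mathrm{Adj}_{i,i'}$, or the indicator of a clean or of a dirty collision at $(i,i')$. The *cores* are windows $i-1,i,i+1$ of $X$ and windows $i'-1,i'$ of $X'$.

**Lemma 5.** Let $X,X'$ be independent chains from $\lambda$ or $\pi$, with at most $\Lambda^2$ windows. Let $i,i'\ge3$, with window $i$ not the last of $X$.

1. Given one chain, and the other up to the start of its core, $\Phi$ has conditional expectation $\prec q$.
2. $\mathbf E\Phi$ differs from the corresponding quantity in (H5) by $\prec N^{-\beta/2}q$.

*Proof.* For collisions, (1) is (3.2). For $\mathrm{Adj}$, each of the at most $\ell$ flips of the given window is a $J$-flip with probability $O(\eta_J/\eta_j)$. The other window must then visit the set $A_B$ of its $J$-block. So the expectation is
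$$\prec(\eta_J/\eta_j)(q+\tau\eta_JN^{-2\beta})\prec q,$$
because $(\eta_J/\eta_j)^2\prec N^\beta q$. These bounds also hold for the version of $\Phi$ computed from the cores alone.

The two versions agree except in three cases:

- one chain is not clean;
- the part of one chain before its core interacts with the other chain;
- the part of $X$ after its core interacts with $X'$.

By Lemma 4, the first two cases have probability $\prec N^{-\beta/2}$, and (1) supplies a further factor $q$. In the third case, condition on $X'$ and on the first $i$ windows of $X$, and apply (3.2) to the later windows. Finally, the law at the start of each core is within $K\Lambda^2q$ of $\pi$. By (1), replacing it with $\pi$ costs $\prec\Lambda^2q^2$. ∎

## 4. Mixing at the next level

Fix $j\ge0$ and condition on $\mathcal F_j$. Write $P=P_j$ and $P'=P_{j+1}$. Let $\omega$ be the family of coordinates, which we call the *environment*. Let $\tau$ be the window length, $\pi=\lambda P^\tau$, and $\zeta=\Lambda^{-50}$.

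Two replicas with $r$ windows and a common starting site *separate* if both are admissible, each contains exactly one $(j+1)$-flip, and their last two windows have no crowded source.

**Proposition 6.** Let $r,\ell\prec1$, $p\succ1/\Lambda$ and $L^6r^2\ell\tau/p\le\tau'\le\Lambda^2\tau$. Assume the following for paths of length at most $\tau'$.

- **(M1)** The sum in (H3) is at most $\zeta$. From any site, an admissible window of $P$ touches more than $\ell$ coordinates with negligible probability.
- **(M2)** Under $\mathbf P_\pi$, being not clean has probability at most $\zeta$, and so does touching a given coordinate.
- **(M3)** W.o.p., the $P'$-chain from $\lambda$ or $\pi$ is inadmissible with probability $\prec\tau'^2/N\le\zeta$. It touches a given coordinate with probability at most $\zeta$.
- **(M4)** From any site, it is negligibly likely that the annealed chain has an admissible initial segment in which a window touches more than $\ell$ coordinates, or more than $L$ windows touch a previously touched coordinate.
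- **(M5)** Two replicas from a common site of law $\pi$ separate with annealed probability at least $p$.

Then (H3) holds w.o.p. for $P'$ and $\tau'$.

*Proof.* Call a quantity *small* if it is $O(\Lambda^{-40})$. Every exploration below touches at most $\Lambda^3$ coordinates.

**Step 1: forgetting.** Start the $P$-chain anywhere, and let $\Sigma$ be a set of at most $\Lambda^3$ coordinates. Restrict to the event that the first two windows are admissible. Outside an event of small probability:

> (F) the rest of the path is clean, and touches neither $\Sigma$ nor any coordinate touched by the first two windows.

Indeed, apply (M1) to the first window and then (M2), to see that everything after the first window is clean. Then condition on the first window, apply (M1) to the second, and use (M2) to avoid the remaining coordinates.

Moreover $\sum_z\pi(z)\|\delta_zP^\tau-\pi\|\le2\zeta$. So on the same event, the conditional law of $X_{3\tau}$ given the first two windows is $\pi$, up to an error of small mean.

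On the event of separation, the last two windows of the replicas are dominated by independent $P$-chains. Apply (F) to each, conditionally on the other. Up to small errors, we obtain:

> (F′) after separation, independent $P$-continuations of the two replicas are clean. They touch no coordinate touched by the replicas or by each other. After one window they are at a pair $(z_1,z_2)$ of law $\pi\otimes\pi$.

This extra window contains a $(j+1)$-flip with conditional probability $o(1)$, by Lemma 1(2). For $j=0$ this uses $\tau\eta_1\to0$, which holds in §6.

**Step 2: typical starting points mix.** We use the entropy increment method of [KV, BDKY]. Put
$$\mu_z=\delta_zP'^t,\qquad\bar\mu=\pi P'^t,\qquad H_t=\mathbb E\sum_z\pi(z)H(\mu_z)\in[0,L],$$
where $H$ is Shannon entropy. Let $t_0=(r+1)\tau$. Let $z_1,z_2$ be the endpoints of two replicas of length $t_0$ from $x$. Pinsker's inequality gives, in every environment,
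$$H(\delta_xP'^{t_0+t})\ge\mathbf E\,H(\mu_{z_1})+\tfrac12\mathbf E\|\mu_{z_1}-\mu_{z_2}\|^2.\tag{4.1}$$

Average over $x\sim\pi$ and $\omega$. In the second term keep only the event of separation. Resample the coordinates touched by the first replica for the first term, and by both replicas for the second. This gives an environment $\tilde\omega$ independent of the paths concerned.

The distance $\|\mu_z^\omega-\mu_z^{\tilde\omega}\|$ is at most the probability that the $\tilde\omega$-chain from $z$ touches a resampled coordinate. Its mean is small, by (M2) for the first term and by (F′) for the second. An error $e$ in total variation changes entropy by $O(eL+e\log(1/e))$. Therefore
$$H_{t+t_0}\ge H_t+\tfrac p2\,\mathbb E\sum_{z,z'}\pi(z)\pi(z')\|\mu_z-\mu_{z'}\|^2-O(L\Lambda^{-40}).$$
Hence there is $t=O(Lt_0/p)$ for which $\Delta=\sum_z\pi(z)\|\mu_z-\bar\mu\|$ has mean at most $10^{-3}$. Fix this $t$.

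For $\tau\le u\le\tau'/2$, put $\Delta_u=\|\pi P'^{t+u}-\bar\mu\|$. This is at most the mean of $\|\mu_{X_u}-\bar\mu\|$ along the $P'$-chain from $\pi$. The same resampling gives $\mathbb E\Delta_u\le10^{-3}+o(1)$.

Let $I_b$ be the probability that the $P'$-chain from $\pi$ touches $b$ and touches at most $\Lambda^3$ coordinates. By (M3) and (M4), the following holds w.o.p. We have $\sum I_b^2\le\Lambda^3\zeta$, and changing any set $\Sigma$ of coordinates changes $\Delta$ and $\Delta_u$ by at most $2\sum_{b\in\Sigma}I_b+o(1)$. Talagrand's inequality now gives, w.o.p.,
$$\Delta\le10^{-2},\qquad\Delta_u\le10^{-2}\ \text{ for all }u.\tag{4.2}$$

**Step 3: every starting point leads to a typical one.** Let $\mathcal G=\{z:\|\mu_z-\bar\mu\|\le1/8\}$. Put $k=\lceil L^3r\ell/p\rceil$ and $T=k(r+4)\tau$. Fix a site $x$.

*Claim.* W.o.p., the annealed chain of length $T$ from $x$ is inadmissible, or at some multiple of $\tau$ it is at a site from which $P'^{t_0}$ gives mass at least $4^{-J}$ to $\mathcal G$.

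Take independent environments $\omega^0,\dots,\omega^k,\tilde\omega$. Run a *main path* from $x$ in $\omega^0$. Cut it as $\alpha_1\upsilon_1\gamma_1\cdots\alpha_k\upsilon_k\gamma_k$, where $\alpha_i,\upsilon_i,\gamma_i$ have lengths $2\tau,\tau,t_0$. Round $i$ is *ready* if $\alpha_i$ is clean and touches no coordinate touched earlier by the main path. In each ready round, run two more paths:

- a *side path* $\gamma_i'$ of length $t_0$ from the initial site of $\gamma_i$, using $\omega^0$ on the coordinates touched by $\gamma_i$ and $\omega^i$ elsewhere;
- a *test* $\xi_i$ of length $t$ in $\tilde\omega$, from the endpoint $z_i$ of $\gamma'_i$.

Abandon any path when one of its windows touches more than $\ell$ coordinates. By (M4), we need only consider the case where the main path is not abandoned and at most $L$ rounds are not ready.

Now assemble an environment $\omega$. On coordinates touched by the main path, use $\omega^0$. On other coordinates touched by side paths, use the value seen by the first of them. Elsewhere use $\tilde\omega$. Each newly queried value has the original law, so $\omega$ and the main path have the correct joint law. Let $\Sigma$ be the set of coordinates touched by the main and side paths.

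Call a ready round a *candidate* if the first $r$ windows of $\gamma_i,\gamma_i'$ separate, $\gamma'_i$ has only one $(j+1)$-flip, and $\|\mu^{\tilde\omega}_{z_i}-\bar\mu^{\tilde\omega}\|\le1/20$. Condition on an environment $\tilde\omega$ satisfying (4.2). The last requirement then holds on a set of $\pi$-measure at least $4/5$. By Step 1 and (M5), given the earlier rounds,
$$\mathbb P(\text{candidate})\ge\tfrac p2\,\mathbb P(\text{ready})-O(\Lambda^{-40}).$$
So $\exp(\frac p8 1_{\rm ready}-1_{\rm candidate})$ has conditional mean at most $1+O(\Lambda^{-40})$. Multiplying over the rounds and using Markov's inequality, we get at least $L^3r\ell/10$ candidates w.o.p.

Now stop conditioning on $\tilde\omega$, and reveal it only along the tests. Call a ready round *faulty* if one of the following occurs:

- $\upsilon_i\gamma_i\alpha_{i+1}$ or $\upsilon_i\gamma_i'\xi_i$ is abandoned, is not clean, or touches a coordinate touched by $\alpha_i$ or by any path of an earlier round;
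- separation occurs, and $\alpha_{i+1}$ shares a coordinate with $\gamma_i'\xi_i$, or $\xi_i$ shares one with $\gamma_i$.

By (F) and (F′), a fault has small probability given the earlier rounds. Treating even and odd rounds separately, we get at most $L$ faults w.o.p.

For non-faulty candidates, the sets of coordinates touched by $\gamma_i'\xi_i$ are pairwise disjoint. Apart from $\gamma_i$ and $\gamma_i'$, the only main or side pieces that can touch such a set are $\upsilon_l,\gamma_l,\gamma_l',\alpha_{l+1}$ with round $l$ faulty or not ready. These pieces touch $O(Lr\ell)$ coordinates in total. So for all but $O(Lr\ell)$ candidates, $\gamma_i'$ has weight at least $4^{-J}$ in $\omega$, and $\xi_i$ is completed without touching $\Sigma$.

The tests are independent given everything else. So w.o.p. only $O(L^2r\ell)$ candidates have a test that touches $\Sigma$ with conditional probability above $1/20$. For any remaining candidate, (M3) gives
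$$\|\mu^\omega_{z_i}-\bar\mu^\omega\|\le\tfrac1{20}+\tfrac1{20}+|\Sigma|\zeta\le\tfrac18 .$$
Thus $z_i\in\mathcal G$, which proves the claim.

**Step 4: coupling.** By Step 3, the following holds w.o.p. for every $x$. With probability at least $c$, the $P'$-chain from $x$ becomes inadmissible by time $T$, or is in $\mathcal G$ at a multiple of $\tau$ not exceeding $T$. Conditionally on the first such visit, its law at time $T+t$ is within $1/5$ of $\bar\mu$, by (4.2).

So any two chains can be coupled so that, with probability at least $c'$, they agree at time $T+t$ or one of them is inadmissible. Repeat this $L^2$ times, with one chain started at $x$ and the other from $\lambda$. This takes at most $\tau'$ steps. The sum in (H3) is then bounded, up to a negligible term, by the probability that the chain from $\lambda$ is inadmissible. Apply (M3). ∎

## 5. The inductive step

Assume (H1)–(H6) at level $j$, where $1\le j<J$, and condition on $\mathcal F_j$. Windows, flips and crowding refer to level $j$ unless stated otherwise.

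**Lemma 7.** Let $P'$ be $P_{j+1}$ or $F$, and fix $k$. There is $m'=o(L)$ such that the following event has negligible annealed probability for $k$ replicas from arbitrary sites. They have admissible initial segments of length at most $\Lambda^2\tau$, with no common source, containing more than $m'$ crowded sources or a window with more than $\ell$ flips.

*Proof.* A minimal violating list has at most $m'+2$ crowded sources. By (2.2), and summation over the lengths, it suffices to treat independent $P$-chains.

Join two windows if they touch a common coordinate. Put a loop at a window if it touches a coordinate twice. By (H1) and a union bound over starting sites, we may assume that each window has at most $\ell$ flips and that each edge accounts for at most $m$ crowded sources.

Call a window *bad* if it has a loop or an edge to an earlier window. Condition on the past up to the end of window $i-3$. By (3.1) and (3.2), the segment reaches window $i$ and this window is bad with probability $\prec N^{-3\beta/4}+\Lambda^2N^{-\beta}$. There are at most $k\Lambda^2$ windows. Selecting windows at least three apart, we see that $u$ bad windows occur with probability at most $N^{C-cu}$.

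Given its starting site, a window is independent of the past. So we may expose it first, at the cost of a factor $N$. The same argument then shows that it has $u$ earlier neighbours with probability at most $N^{C-cu}$.

Take $u\to\infty$ slowly enough that $m'=2u^2m=o(L)$. ∎

Since $4^{Jm'}=N^{o(1)}$, Lemma 7 and (2.2) give the following rule.

> **Transfer rule.** A sum over lists of boundedly many admissible paths of length at most $\Lambda^2\tau$, with no common source, has annealed weight at most $K$ times its $P$-weight, plus a negligible term. Each summand may carry a bounded factor depending on boundedly many coordinates, which is replaced by its mean.

Now let $T\prec\Lambda\tau$ be arbitrary, and put $q'=\Lambda^2q$.

**(H1).** A source crowded at level $j+1$ is crowded at level $j$, so Lemma 7 bounds the number of these. An admissible path of length $T$ has $\prec\Lambda$ flips. By the transfer rule and Lemma 1(2), every fixed factorial moment of the number of $j$-blocks in which it has a $(j+1)$-flip is $\prec1$. So it has $\prec1$ such flips.

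**Visits and admissibility.** Let $P'$ be $P_{j+1}$ or $F$. Let $Y$ be the probability that the $P'$-chain of length $T$ from $\lambda$ or $\pi$ is inadmissible or visits $A\in\mathcal A$.

To bound $\mathbb EY^k$, run $k$ replicas in turn. Stop each when it visits $A$, is about to become inadmissible, or reaches a source of an earlier stopped replica. The transfer rule applies to the stopped paths. For $P$-chains, Lemma 4 and (3.2) bound the conditional probability that the next chain stops by $K(q'+\Lambda\tau|A|/N)$. As $k$ is arbitrary,
$$Y\prec q'+\Lambda\tau|A|/N.\tag{5.1}$$
In particular, the $P'$-chain touches any given coordinate with probability $\prec\Lambda N^{-\beta}$.

**(H3).** From now on $P'=P_{j+1}$. Apply Proposition 6 with $r=3$. Conditions (M1)–(M4) follow from (H1), (H3), Lemma 4, (5.1) and Lemma 7.

For (M5), take a clean fork. Its branching site $x$ is a $(j+1)$-flip with probability at least $cw_j(x)/\Lambda$, by Lemma 1(2). At each other flip, the required transition has $P'=1$ with probability at least $(1-C/\Lambda)P$. These events are independent. So (H4) gives $p\succ1/\Lambda$.

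We obtain (H3) for some multiple $\tau'=\tau_{j+1}$ of $\tau$ with $1/\eta_{j+1}\le\tau'\prec\Lambda\tau$.

**Concentration.** The remaining quantities are sums over paths that touch $\prec\Lambda$ coordinates. For single paths, (5.1) and Lemma 2 give
$$|\sqrt Y-\sqrt{\mathbb EY}|\prec\Lambda N^{-\beta/2}.\tag{5.2}$$
The same holds for forks, because each root-to-tip marginal of the fork weight is at most $K$ times the law of the chain.

**(H2).** It remains to bound the probability $Y$ of an admissible path of length $10\tau'$ with a crowded $(j+1)$-flip. Such a path is not clean at level $j$, and one of its at most $m'$ crowded sources is a $(j+1)$-flip. Thus
$$\mathbb EY\prec\Lambda^{-1}\big(\Lambda N^{-3\beta/4}+\Lambda^2N^{-\beta}\big)\prec N^{-3\beta/4}.$$
Now apply (5.2).

**(H4).** Consider $P$-forks of length $4\tau'$ from $\lambda$ that branch in a given window inside $[\tau',2\tau')$. By (H4) and Lemma 4(1), those that are clean during the three windows starting there have weight $\succ1$.

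Requiring the whole fork to be clean removes weight $\prec N^{-\beta/2}$. For each root-to-tip path this follows from Lemma 4. For an interaction between a later window of one branch and the other branch, it follows from (3.2).

There are $\tau'/\tau\succ\Lambda$ branching windows, and $\mathbb Ew_{j+1}\asymp w_j/\Lambda$. By (2.1), these forks have total weight of mean $\succ1$ at level $j+1$. They are also clean at level $j+1$. Apply (5.2), and discard the first $\tau'$ steps.

**(H5).** We have proved (H1)–(H3) at level $j+1$. By Lemma 5 at that level, we may use two chains of length $4\tau'$ from $\lambda$, and their third $\tau'$-windows.

These contain $(\tau'/\tau)^2$ pairs of $\tau$-windows. Apply (H5) and Lemma 5 at level $j$ to each pair. Collisions that are clean at level $j$ are clean at level $j+1$. By (2.1), they have annealed probability $(\sigma^2+o(1))\tau'^2/N$. By the transfer rule, all other collisions, and $\mathrm{Adj}$, have annealed mean $\prec N^{-\beta/2}q'$.

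By Lemma 5(1) at level $j+1$, Lemma 2 applies with $u\prec\Lambda N^{-\beta}q'$. It gives
$$|\sqrt Y-\sqrt{\mathbb EY}|\prec\Lambda N^{-\beta/2}\sqrt{q'},\tag{5.3}$$
which proves (H5).

**(H6).** We may assume $0\le\phi\le1$. Let $Y$ be the mean of $\phi(X_{\tau'})$ over the $P'$-paths from $\lambda$ that are clean at level $j$. By (2.1) and Lemma 4, $\mathbb EY=\pi(\phi)+o(1)$. Apply (5.2). The case $\phi=1$ shows that the other paths have mass $o(1)$.

This completes the inductive step.

## 6. The first level

At level $0$ every site is undecided and nearby orbits are strongly dependent. We replace (2.2) by a count of inverse branches.

Let $F_1$ be a random map whose values, given $\mathcal F_1$, are independent with laws $P_1(x,\cdot)$. Its orbits realize independent $P_1$-chains until a source is repeated. Adjoin its auxiliary randomness to the coordinates. Let $F_*$ be $F$ or $F_1$. In this section all lengths are $O(T_0)$, and $\tau_0=\lceil L^3\rceil$.

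A path of positive weight ending at $y$ stays within $C\eta_0/N$ of a unique $g$-orbit ending at $y/N$. We call this orbit its *shadow*.

**Lemma 8.**

1. If $gz=y/N$, then $y$ has at most one $F_*$-preimage near $z$. It has one with probability $(1+O(1/\eta_0))/g'(z)$.
2. The paths with shadow $z,\dots,g^tz$ have total $P_0$-weight $(1+o(1))/(g^t)'(z)$. Hence $N\lambda P_0^t(y)=(1+o(1))\mathcal L_g^t1(y/N)\asymp1$.
3. $\max_x\|\delta_xP_0^{\tau_0}-\lambda P_0^{\tau_0}\|$ is negligible.

*Proof.* Before rounding, the values at consecutive sites differ by at least $1+1/R-o(1)$. This gives uniqueness.

On the $O(\eta_0)$ relevant sites, the function being rounded is within $N^{-c}$ of an affine function of slope $g'(z)$. Its intercept has a density of total variation $O(1/\eta_0)$. So it is nearly uniform modulo $g'(z)$, which gives (1). Since $T_0/\eta_0\to0$, (2) follows.

For (3), note that $P_0(x,y)\ge c/\eta_0$ when $|y-Ng(x/N)|\le\eta_0/4$. By expansion, for any constant $C_1$, after boundedly many steps the law from $x$ is at least $c/\eta_0$ on an interval of $C_1\eta_0$ sites. Let $I$ be its middle third. If $C_1$ is large, every path whose shadow starts in $I$ starts in this interval. For $t=\lceil CL\rceil$ we have $\mathcal L_g^t1_I\ge c\eta_0/N$. By (2), the kernel $P_0^{O(L)}$ is then at least $c/N$ everywhere. Doeblin's argument gives (3). ∎

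An *exit* is a $k$-old time followed by $k/2$ sources that are not $k$-old. A path is *spaced* if it has no $n_0$-old time. Spaced paths have no crowded source.

**Lemma 9.** Let $k\in\{n_0,n_0/10\}$, $T=O(T_0)$ and $|\Sigma|\le T$. Condition on the coordinates touched by $\Sigma$.

1. Fix $r,u$. The expected number of $F_*$-orbit segments of length $t\le T$ ending at a given site, with $\chi_k\le r$ and at least $u$ exits, is $\prec N^{-cu}$.
2. If $r_*=r_*(R)$ is large, the expected number of sites whose orbit of length $T$ has $\chi_k>r_*$ is $\prec1$.
3. $\mathbb E|F_*^{-t}(y)|\prec1$. The expected number of sites whose orbit has an $n_0$-old time before $T$ is at most $N^{1-c}$.

*Proof.* Fix a shadow $(z_s)$. Let $\Xi$ be a set of times at which the $z_s$ are at distance at least $\varepsilon^{1/3}$ from each other and from $\Sigma$. We claim that the corresponding orbit segment exists with probability at most
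$$C\prod_{s\in\Xi}1/g'(z_s).\tag{6.1}$$
Join two times if their points are within $5\varepsilon$. Each resulting cluster has diameter at most $5T\varepsilon$, so the times in $\Xi$ lie in different clusters. Expose the segment backwards. At the latest time of each such cluster, the coordinates are new, and Lemma 8(1) applies. Since $g'$ varies by $N^{-c}$ on a cluster, (6.1) follows. Any set of times that are not old may serve as $\Xi$.

Let $e_0,e_1,\dots$ be the base-$d$ digits of $\kappa(z_0)$. If $s$ is old, then the digits $e_s,\dots,e_{s+k-1}$ have $O(T)$ possible values given the earlier digits. This is clear for closeness to $\Sigma$. For closeness to $z_{s-p}$, write $\kappa(z_{s-p})=(M+\kappa(z_s))/d^p$, where the integer $M$ is known. Then $(1-d^{-p})\kappa(z_s)$ is known modulo $1$ up to $2d^{-k}$, which leaves $O(1)$ possibilities.

(1) Cover the old times greedily by intervals of $k/4$ times. Fix these intervals, and which of them contain exits, in $T^{O(r)}$ ways. Each interval contains at most one exit. Let $\Xi$ be the complement of the intervals, and sum (6.1) over the digits.

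Each interval contributes $O(T)$. If it contains an exit, the next $k/4$ times lie in $\Xi$ and their digits are already determined. This gives a further factor $(1+1/R)^{-k/4}\le N^{-c}$. Each remaining stretch contributes $O(1)$, by bounded distortion. This proves (1).

(2) Choose a constant $u$ with $cu>2$. Choose a constant $r_0$ such that $r_0k/4$ digits determine a point to within $1/N$. Let $r_*=r_0(u+1)$. Among the first $r_*$ greedy intervals, either $u$ contain exits, or $r_0$ consecutive ones contain none. The first case is covered by (1), summed over endpoints and lengths.

In the second case, let $t$ be the start of the first of these $r_0$ intervals. Successive starts differ by at most $k$. So, given $e_0,\dots,e_{t-1}$, the next $r_0k/4$ digits have $T^{O(1)}$ possible values. The site at time $t$ therefore has $\eta_0T^{O(1)}\prec1$ possible values. This site and the earlier digits determine the preceding segment up to two choices. Summing (6.1) as before gives a total $\prec1$.

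(3) The first statement follows from (1) and (2). For the second, extend the orbit to length $2T+T_0$. If it has an old time before $T$, then it has an exit or $\chi_{n_0}>r_*$. ∎

An inadmissible orbit, suitably extended, has $\chi_{n_0/10}>r_*$. Lemma 9 holds conditionally on any fixed number of other orbits, so it bounds all moments of these counts. Therefore, w.o.p.,
$$|F_*^{-t}(y)|\prec1,\qquad\#\{\text{inadmissible orbits}\}\prec1,\qquad\#\{\text{orbits not spaced}\}\le N^{1-c}.\tag{6.2}$$
This gives **(H2)** at level 1, with $\tau_1=T_0$.

**Lemma 10.** W.o.p., the following holds for any two admissible $F_1$-orbit segments $\gamma,\gamma'$ with no common source. Relative to $\Sigma=\gamma$, the segment $\gamma'$ has $\chi_{n_0}\le L^{0.1}$.

*Proof.* Write $n=n_0$. By cutting into pieces, we may assume that the lengths are at most $T_0$. Fix $A$.

First, with probability $1-N^{-A}$, no orbit stays at $D$-distance in $(0,d^{-n}]$ from an admissible orbit for $C_AL$ steps. Indeed, their gap, counted in sites, never decreases, and grows geometrically once it exceeds a constant. While it is below that constant, it increases with conditional probability at least $c$ whenever the coordinates are new. By admissibility, they are new at all but $O(L)$ times.

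Call a time of $\gamma'$ *exceptional* in three cases:

- it is the last time of $\gamma'$;
- it is $(n/10)$-old within $\gamma'$;
- its site is within $D$-distance $3d^{-n/2}$ of the last source of $\gamma$, or of an $(n/10)$-old source of $\gamma$.

The exceptional times are covered by $O(1)$ intervals of length $n$. To see this in the third case, cover the relevant times of $\gamma$ by $r_*+1$ intervals of $n/40$ times, and let $b$ be the right end of one of them. Within $n/40$ steps, $\gamma'$ ends or comes within $d^{-n/10}/2$ of $\gamma_b$. All such visits but the first fall under the second case.

Now take an $n$-old time of $\gamma'$ with no exceptional time in the next $C_AL+n$ steps. Then $\gamma'$ is within $d^{-n}$ of a point of $\gamma$. Follow both orbits until their distance exceeds $d^{-n}$. For $n/2$ steps it lies in $(d^{-n},2d^{-n/2}]$.

None of these times is $n$-old. Otherwise two points of $\gamma$ would be within $3d^{-n/2}$ of each other, and the time would be exceptional. So we have found an exit.

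Consequently, when $\chi_n(\gamma')$ first reaches $r$, there have been at least $r/C_A'-C$ exits. For a large constant $r$, Lemma 9(1) and a union bound show that this has probability at most $N^{-A}$. ∎

Consider an orbit segment of length $n_0$. A site that touches a coordinate already touched by the segment lies in $Z$, so it is not a $1$-flip. Every other site is a $1$-flip with conditional probability at most $C\eta_1$. So w.o.p. each such segment contains at most $L^{0.6}$ sites of $S_1$.

At least half of the crowded $1$-flips of two segments occur at $n_0$-old times. By Lemma 10, there are $O(L^{0.7})$ of them. The total number of flips is at most $2T_0\prec1$. This gives **(H1)** at level 1.

**Lemma 11.** Let $n\ge cL$ and $R^{8n}\varrho\le1$. Let $\Sigma$ consist of $O(T_0)$ points, and let $n<u=O(T_0)$. Fix $z_0$, and consider the inverse orbits $z_0,\dots,z_u$, with $gz_{s+1}=z_s$, for which $z_u$ is within $C\varrho$ of $\Sigma\cup\{z_0,\dots,z_{u-1}\}$. They satisfy $\sum1/(g^u)'(z_u)\le N^{-c'}$.

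*Proof.* Fix $z_0,\dots,z_{u-n}$. Then $z_u$ is within $\varrho^{1/2}$ of one of $O(T_0)$ known points. Indeed, if it is close to $g^pz_u$ with $p<n$, then it is within $CR^{2n}\varrho$ of $g^{kp}z_u$ for some $kp\in[n,2n)$, and this point is known.

The $g^n$-preimages of $z_{u-n}$ are $R^{-n}$-separated. So only $O(T_0)$ of them qualify. Each has weight at most $(1+1/R)^{-n}$. ∎

**Lemma 12.** Let $X,X'$ start independently from $\lambda$. They are either $F_1$-orbits or independent $P_0$-chains. Let $s,s'\ge1$. The probability that $X_s=X'_{s'}$, reached through different inverse branches, and that $X$ and $X'[0,s']$ have a crowded source, is at most $N^{-1-c}$.

*Proof.* Extend $X$ by $n_0$ steps. It fails to be spaced with probability at most $N^{-c}$, in both models by (2.1). Given $X$, the event $X'_{s'}=X_s$ has probability $\prec1/N$, by Lemma 9(3) or Lemma 8(2). So we may assume that $X$ is spaced.

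Take the last source of $X'[0,s']$ that lies within $3\varepsilon$ of a source of the unextended $X$, or of a later source of $X'[0,s']$. Say it occurs at time $s'-u$.

Suppose $u\le n_0$, and iterate $u$ times. If the source is close to $X_v$, then $X_s$ is close to $X_{v+u}$. Spacing forces $v+u=s$, so the two paths arrive through the same branch, a contradiction. If it is close to the source $p$ steps later, then $X_s$ is close to $X_{s+p}$, again a contradiction. Hence $u>n_0$.

The steps after time $s'-u$ touch distinct new coordinates. By Lemmas 8(2) and 11, they have total weight at most $N^{-c}$. The earlier steps contribute $\prec1/N$, by Lemma 9(3) or Lemma 8(2). ∎

**Lemma 13.** The expected number of sites $y$ for which the following fails is at most $N^{1-c}$. The $F_1$-orbits of $y$ and $y+1$, of length $4T_0$, are spaced and disjoint, and after time $L^5$ each stays at distance more than $3\varepsilon$ from the whole of the other.

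*Proof.* Spacing follows from Lemma 9(3). If spaced orbits of $y$ and $y+1$ meet, they first meet at positive times and through different branches. Their initial sources are crowded. Lemma 12 bounds the expected number of such pairs of starting sites by $N^{1-c}$.

Now condition on the orbit of $y$, and use it as $\Sigma$. By Lemma 10, the orbit of $y+1$ has $\tau_0$ consecutive times before $L^5$ that are not $n_0$-old. From the first of these until its next old time, it is dominated by a $P_0$-chain. After $\tau_0$ steps, that chain has law at most $C/N$ at every site. So it approaches $\Sigma$ again with probability at most $N^{-c}$. Sum over the starting time, and exchange the two orbits. ∎

We now finish the proof of Proposition 3 at level 1.

**(H3).** Apply Proposition 6 with $j=0$, $\tau=\tau_0$, $\tau'=T_0$, $\ell=2\tau_0$ and $r=\lceil L^2\rceil+3$. Conditions (M1)–(M3) follow from Lemma 8, (2.1) and (6.2). Condition (M4) follows from the definition of admissibility.

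By Lemma 1(4), two replicas take different first steps with probability at least $c\eta_1$. The probability that either is inadmissible or not spaced, or that the conclusion of Lemma 13 fails for the two successors, is at most $N^{-c}$. The probability that a spaced replica starts at a $1$-flip and meets a second one is $O(r\tau_0\eta_1^2)$. So (M5) holds with $p=c\eta_1$.

By (6.2), a chain touches a given coordinate with probability $\prec\varepsilon$. So the concentration bounds (5.2) and (5.3) hold here as well, with $q'=T_0^2/N$. It remains to compute annealed means.

**(H4).** Consider forks of length $4T_0$ from $\lambda$ that branch at time $T_0$. By Lemmas 1(4) and 8(2), their mean weight is at least $c\eta_1$. Remove:

- those with a root-to-tip path that is inadmissible or not spaced;
- those for which the conclusion of Lemma 13 fails;
- those with another $1$-flip within $L^5+1$ steps after branching.

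By (6.2), this removes mean weight $O(N^{-c}+L^5\eta_1^2)$. The remaining forks are clean at level 1, and $\eta_1\succ1$.

**(H5).** By Lemma 5 we may start from $\lambda$ and use third windows. By Lemma 8(2), for $s,s'\ge T_0$, two $P_0$-chains reach a common site at times $s,s'$ through different branches with probability
$$\frac{1+o(1)}N\int\sum_{z\ne z'\in g^{-1}y}\frac{\rho_g(z)\rho_g(z')}{g'(z)g'(z')}\,dy=\frac{1+o(1)}N\int\Big(\rho_g^2-\frac{\rho_g^2}{g'}\Big)=\frac{\sigma^2+o(1)}N .$$
By Lemma 12 and (2.1), the annealed probability has the same asymptotics, and crowded configurations contribute at most $N^{-1-c}$. By (6.2), configurations with an inadmissible orbit contribute $\prec N^{-2}$. Sum over $s,s'$.

Finally, by (6.2) and Lemma 1,
$$\mathbf E\,\mathrm{Adj}\prec N^{-2}\sum_{x,x'}\Psi_1(x,x')\prec\eta_J^2N^{-2\beta}\prec N^{-1-\beta}.$$

**(H6).** The argument of §5 applies, using Lemma 8(2).

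Proposition 3 is proved. ∎

## 7. Proofs of Theorems A and B

### 7.1 Theorem A

Choose $\beta<\delta$, so that $\tau_J\ge N^{1/2-\delta}$. Let $\tau_j\le k\le\tau_{j+1}$. Repeat the proof of (H6) in §5, with $P'=F$ and time $k$. This is allowed because (5.1) was also proved for $F$. We get, w.o.p.,
$$\int\phi\circ F^k\,d\lambda=\mu_g(\phi)+o(1).$$
For $k\le T_0$, the same argument at level $0$ uses (6.2) and Lemma 8(2), and gives the value $\int\phi\circ g^k\,dx+o(1)$.

Since $f-g\to0$ in $C^2$, we may replace $g$ by $f$, uniformly in $k$. Take a union bound over $k$ and apply Borel–Cantelli, for countably many $\phi$ and $\delta$. Prevalence is proved in §7.3.

### 7.2 Theorem B

Condition on $\mathcal F_J$, and drop the index $J$. Thus $q=N^{-\beta+o(1)}$. Run $k$ independent $P$-chains from $\lambda$ for $M\sqrt N$ steps, with $k,M$ fixed. They have $n\asymp q^{-1/2}$ windows. By Lemma 4(1), any two consecutive windows are admissible with probability $1-o(1)$.

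**Intersections.** Cut each chain into segments of $\lfloor\Lambda\rfloor$ windows, each preceded by a gap of one window. By Lemma 4(1), the segments can be coupled with independent chains from $\pi$, with failure probability $\prec nq$. Some segment is inadmissible with probability $\prec n\Lambda q$. By (3.2), a gap takes part in an intersection with probability $\prec nq+n^2q/\Lambda$. All these bounds tend to $0$.

Write $Q=(\lfloor\Lambda\rfloor\tau)^2/N$. By (H5) and Lemma 5, two independent segments are admissible and intersect with probability $(\sigma^2+o(1))Q$. Boundary windows contribute only $\prec\Lambda q$. By (3.2), this probability is $\prec Q$ conditionally on either segment.

There are $O(Q^{-1/2})$ segments, and disjoint pairs of segments are independent. The Chen–Stein theorem [AGG, Theorem 2] bounds the total variation distance from a family of indicators to independent Poisson variables by a constant times $\sum(\mathbb EI\,\mathbb EI'+1_{I\ne I'}\mathbb E\,II')$. The sum is over indicators sharing a segment, and here it is $\prec Q^{-3/2}Q^2\to0$.

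So the unordered pairs of intersecting segments, with times divided by $\sqrt N/\sigma$, converge to a Poisson process of unit intensity. Stop the chains in turn, as in the statement of the theorem. When the list has rescaled length $t$, the next hit occurs at rate $t$, at a uniform position. This is the asserted limit law.

**Return to $F$.** By (2.1), it suffices to show that the stopped chains have no crowded source with probability $1-o(1)$.

Crowding between windows at most four apart has probability $\prec nN^{-3\beta/4}$. Crowding between distant windows, one of them among the first three of a chain, has probability $\prec nN^{-\beta}$.

Any other crowded pair is counted by the core version of $\mathrm{Adj}$, because the stopped chains have distinct sources. By (3.1), Lemma 5(1) and (H5), the expected number of such pairs is
$$\prec n^2(N^{-\beta/2}q+q^2)\to0 .$$
Since $\sigma(g)-\sigma(f)\to0$, the limit law holds for $f_N$.

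**Measures.** The averages of $\phi$ over the independent segments have mean $\mu_g(\phi)+o(1)$, by (H6) and Lemma 4(1). Kolmogorov's maximal inequality gives the same average over every time interval of length at least $c\sqrt N$, with probability $1-o(1)$. By the limit law, the cycle reached from a uniform site has length at least $c\sqrt N$ with probability close to $1$ when $c$ is small. Hence $\mu_N\to\mu_f$ in probability.

For $\tau_J\le k\le\sqrt N$, use two chains of length $k$. They have distinct uncrowded sources except with probability $O(\sigma^2k^2/N)+o(1)$. Their endpoints have law within $o(1)$ of $\pi\otimes\pi$. Thus
$$\mathbb E\Big|\int\phi\circ F^kd\lambda-\mu_g(\phi)\Big|^2\le C\|\phi\|_\infty^2\sigma^2k^2/N+o(1),$$
with an absolute constant $C$. Smaller $k$ were treated in §7.1.

### 7.3 Smooth perturbations and prevalence

For fixed $R$, our estimates are uniform in $g$, and they involve only the amplitudes $a_i$ with $i\le L$. Let $N_R$ be a threshold beyond which all the conclusions above hold with error at most $1/R$. Here we take $\delta=1/R$, at most $R$ orbits, and the first $R$ functions of a fixed dense sequence. In §7.1 we also require the failure probability to be at most $N^{-2}$.

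Choose a nondecreasing sequence $R_i\to\infty$, with $R_i\ge8$, so slowly that $N\ge N_{R_{\lceil\log N\rceil}}$ for large $N$. Any data allowed in §1 satisfy our assumptions with $R=R_{\lceil\log N\rceil}$ once $N$ is large. This proves both theorems for all the stated amplitudes.

We used the smallness of $a_1$ only to make $g$ expanding. If $f$ is expanding, then so is $g$ for large $N$. So for every $C^r$ circle map $f_0$, almost surely $f$ is not expanding or satisfies Theorem A. The law of the perturbation with $a_i/a_{i+1}=R_i$ is compactly supported in $C^\infty$. This is the definition of prevalence. ∎

## 8. Proof of Theorem C

**Proposition 14.** Let $g$ be a $C^{1+\theta}$ expanding map, $O$ a periodic orbit of $g$, and $\delta>0$. For large $N$ there are $C^\infty$ functions, tending to $0$ in any prescribed $C^s$ norm, whose addition to $g$ gives maps $f$ with the following property. The map $f_N$ has a cycle of period $|O|$ within $1/N$ of $O$, and at least $(1-2\delta)N$ sites reach it within $7\delta\sqrt N$ steps. No value of $f$ on the grid is a rounding tie.

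Take geometric amplitudes with a large ratio, and set the inactive variables to $0$. It suffices to show that the property has positive probability. Let $\tilde O$ be the set of sites nearest to $O$, and fix $y\in\tilde O$.

Let $G_j$ be the probability that the $P_j$-chain from $\pi$ first visits $y$ in its third window and is clean until then. By (3.2), the corresponding probability from any starting site is $\prec q$. The next lemma lets us attach such a route to $y$ to a given configuration.

**Lemma 15.** Suppose (H1)–(H3) hold at level $j$, and $G_j\succ q$. Let $X^1,\dots,X^k$ be independent chains from $\lambda$ with at most $N^{0.6\beta}$ windows. Let $E^-\supset E^+$ be events determined by $X^2,\dots,X^k$ and by the first $n-1$, respectively $n+1$, windows of $X^1$. Assume that
$$\mathbf P(E^-)\ge N^{-C},\qquad\mathbf P(E^-\setminus E^+)\le N^{-c}\,\mathbf P(E^-),\qquad\mathbf P(E^-\mid X^l)\prec\mathbf P(E^-)\ \text{ for each }l.$$
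Let $W_0$ be the event that $X^1$, from the start of window $n+1$, realizes the event defining $G_j$. Let $W\subset W_0$ require also that its part after window $n+1$, up to $y$, interacts with neither its first $n$ windows nor the other chains. Then $\mathbf P(E^-\cap W_0)$ and $\mathbf P(E^+\cap W)$ both equal $(1+o(1))\mathbf P(E^-)G_j$.

*Proof.* By the last assumption, an event concerning one chain and of probability $N^{-c}$ has probability $\prec N^{-c}$ given $E^-$. So by Lemma 4(1), the law at the end of window $n$, given $E^-$, is within $N^{-c}$ of $\pi$. This gives the estimate for $E^-\cap W_0$.

Given everything up to the end of window $n+1$, the event $W_0$ has probability $\prec q$. So we may replace $E^-$ by $E^+$.

Now condition on the other chains and on the first $n$ windows, and apply (H3) to window $n+1$. On $W_0$, the law of the final part is at most a fixed measure of mass $\prec q$, plus a measure of mass $\prec q^2$. A given final part interacts with each chain with probability $\prec N^{-0.4\beta}$, by Lemma 4(2). This remains true given $E^-$. So replacing $W_0$ by $W$ costs $\prec N^{-c}q\,\mathbf P(E^-)$. ∎

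*Proof of Proposition 14.* Let $\mathcal C$ be the event that $P_1$ maps each site of $\tilde O$ to the next with probability $1$. We prove by induction on $j$ that
$$\mathbb P\big(\mathcal C,\ G_j\ge\tau_j^2/(KN)\big)\ge N^{-C}.\tag{8.1}$$
Since Proposition 3 holds w.o.p., we may assume its conclusions on this event.

**Level 1.** We have $\mathbb P(\mathcal C)\ge(c/\eta_0)^{|O|}$. The point of $O$ near $y$ has a preimage $z\notin O$. The paths of length $3T_0+1$ from $\lambda$ that reach $y$ through $z$ have $P_0$-weight at least $c/N$.

Choose $\varrho=N^{-c}\ge3\varepsilon$ such that distance greater than $\varrho$ implies $D>d^{-n_0/10}$. During its first $c'L$ steps, an inverse orbit through $z$ cannot come within $2\varrho$ of $O$ or of itself, since $z$ would then be close to $O$. By Lemma 11, most of the weight is therefore carried by paths whose sources are $\varrho$-separated from each other and from $\tilde O$.

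These paths are clean, and independent of $\mathcal C$. So $\mathbb E[G_1\mid\mathcal C]\ge c/N$. As $G_1\le1$, (8.1) follows for $j=1$.

**From $j$ to $j+1$.** Let $Y\le G_{j+1}$ be the probability that the $P_{j+1}$-chain from $\lambda$ first visits $y$ in $[3\tau',4\tau')$ and is clean at level $j$ until then. By (2.1) and Lemma 4, $\mathbb E[Y\mid\mathcal F_j]\prec\Lambda q$.

Apply Lemma 15 to the events that two chains collide cleanly at $(i,i')$. Its hypotheses hold by Lemma 5 and (H5). We obtain configurations of weight $\succ q^2$ in which two paths merge and continue together to $y$, with no crowded source when the common part is listed once.

Let $n$ and $i'+n-i$ range over the middle third of $[3\tau'/\tau,4\tau'/\tau]$, and let $2\le n-i\le\Lambda/\ell$. There are $\succ\Lambda^3$ choices. The common part then has $O(\Lambda)$ flips. At each of them, Lemma 1 gives $\mathbb E[P_{j+1}^2\mid\mathcal F_j]\ge(1-C/\Lambda)P_j$. Hence
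$$\mathbb E[Y^2\mid\mathcal F_j]\succ\Lambda^3q^2\succ\Lambda^2q\;\mathbb E[Y\mid\mathcal F_j].$$
Since $Y\le1$, it follows that $Y\ge\Lambda^2q/K$ with conditional probability at least $N^{-3}$. This proves (8.1).

**Level $J$.** Let $n=\lceil3\delta\sqrt N/\tau\rceil$, and let $X^1$ have $n\pm1$ windows. Stop each of $X^2,X^3,\dots$ in turn when it hits its own past, $X^1$, or an earlier stopped chain. Let $E^\pm$ be the event that:

- $X^1$ is admissible;
- each of $X^2,\dots,X^k$ stops at a time in $[\delta\sqrt N,2\delta\sqrt N]$, on the first $n-2$ windows of $X^1$;
- no source is crowded.

Define $\hat E^\pm$ in the same way with one more chain $X^{k+1}$, which is required to stop before time $\delta\sqrt N$ and not on its own past.

By §7.2, $\mathbf P(E^-)$ is bounded below. In the Poisson limit, with time in units of $\sqrt N$, the extra chain hits the others at rate at least $\sigma^2k\delta$. It hits itself at rate at most $\sigma^2\delta$. So for a large constant $k$, $\mathbf P(\hat E^-)\ge(1-\delta)\mathbf P(E^-)$. Adding two windows changes these probabilities by at most $N^{-c}$, by (3.1) and (3.2). So Lemma 15 applies to both pairs of events.

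On $E^+\cap W$ the paths form a tree leading to $y$, with no crowded source. The same holds on $\hat E^+\cap W$. By (2.1), such trees have the same probabilities for the true map $F$ as for the chains.

Condition on the event, of positive probability, that $k$ uniform orbits of $F$ form a tree of the first kind. By Lemma 15, a further uniform site then reaches $y$ within $7\delta\sqrt N$ steps with probability at least $1-\delta-o(1)$. So with positive probability at least $(1-2\delta)N$ sites do so. Rounding ties have probability zero. ∎

*Proof of Theorem C.* Say that $f$ has property $(O,m)$ if for some $N\ge m$ the following holds, with no rounding ties. The map $f_N$ has a cycle of period $|O|$ that follows $O$ at distance less than $1/m$, and at least $(1-1/m)N$ sites reach it within $\sqrt N/m$ steps.

Periodic orbits vary continuously with $f$, and $f_N$ is locally constant in the absence of ties. So this property is open. By Proposition 14 it is dense; for $r=1$, first approximate by a smooth map. There are finitely many periodic orbits of period at most $m$. So the maps with property $(O,m)$ for all of them form an open dense set. Intersect these sets over $m$.

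For $f$ in the intersection, $(\mu_N)$ accumulates on every periodic measure. Periodic measures are dense among the invariant ones [S]. Finally, let $O=\{z\}$ be a fixed point, and let $N_m$ be given by property $(O,m)$. Then $k_m=\lceil\max(\sqrt{N_m}/m,\,N_m^{1/3})\rceil$ has the required properties. ∎
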